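# Which numbers are spectral radii of graphs, or eigenvalues of regular graphs?

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a real number $\lambda>3/\sqrt2$ is the spectral radius of a finite graph if and only if it is an algebraic integer whose conjugates all lie in $[-\lambda,\lambda]$. We also prove that, for every $D\ge3$, the eigenvalues of $D$-regular graphs are exactly the algebraic integers whose conjugates all lie in $[-D,D]$. As applications, we decide when the spectral radius order, which governs equiangular lines, is finite for $\lambda>3/\sqrt2$, and we show that every Salem number greater than $2$ is a pseudo-Anosov stretch factor.

## 1. Introduction

Graphs are finite and simple, and eigenvalues are those of the adjacency matrix. The spectral radius $\lambda$ of a graph satisfies

$$\lambda\text{ is an algebraic integer, and all its conjugates lie in the real interval }[-\lambda,\lambda].\tag{P}$$

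We study the converse.

### Previous results

Hoffman [6] and Shearer [15] determined the limit points of the set of spectral radii. Every number at least $\sqrt{2+\sqrt5}\approx2.058$ is one. The graphs with spectral radius at most $\sqrt{2+\sqrt5}$ were classified in [16, 2, 1]. Woo and Neumaier [18] described the structure of connected graphs with spectral radius up to $3/\sqrt2\approx2.121$. All of these are trees or unicyclic. Lu and Man [11] proved an analogous structure theorem for hypergraphs.

Much less is known about the set of spectral radii itself. For directed graphs it was determined by Lind [10]. For undirected graphs, Ding, Ge and Liu [3] showed that (P) is sufficient if $\lambda\le2$ or $\lambda$ is quadratic. Schildkraut [14, Remark 6.2] observed that (P) is not sufficient for some $\lambda$ slightly above $2$. Dong [4] gave a recursive description of the set, with no stopping bound on negative instances. The question controls the asymptotics of equiangular lines [7, 8], and Zhao [19] points out that no general way is known to certify that a number is not a spectral radius.

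Estes [5] proved Hoffman's conjecture that every totally real algebraic integer is an eigenvalue of some graph, and Salez [13] showed that a tree suffices. These theorems do not bound the spectral radius or the degrees of the graph in terms of the size of the conjugates. By Kronecker's theorem, the eigenvalues of $2$-regular graphs are the algebraic integers with all conjugates in $[-2,2]$. We know of no such characterization for any degree $D\ge3$.

### New results

**Theorem A.** *A real number $\lambda>3/\sqrt2$ is the spectral radius of a graph if and only if it satisfies* (P). *The graph can be chosen connected and bipartite, with more edges than vertices.*

**Theorem B.** *Let $D\ge3$. A number is an eigenvalue of a $D$-regular graph if and only if it is an algebraic integer whose conjugates all lie in the real interval $[-D,D]$.*

In both theorems necessity is immediate, since conjugates of eigenvalues are eigenvalues. Theorem A and the structure theorems above give the following exact description.

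**Corollary C.** *The spectral radii of connected graphs with more edges than vertices are precisely the numbers greater than $3/\sqrt2$ that satisfy* (P).

For arbitrary graphs, only the interval $(\sqrt{2+\sqrt5},\,3/\sqrt2)$ remains, and we do not settle it. Further consequences are given in Section 7.

### Method

We build the graph together with its eigenvector. Attaching a pendant tree changes the eigenvalue equation at one vertex by an element of a number field. Sections 3 and 5 show that these elements can approximate prescribed values in all real embeddings at once. Section 2, the main step, converts such approximations into an exact finite solution.

The recursion for pendant trees is classical. It appears in [13] and in the normal labellings of [11]. The greedy construction in Lemma 4 is Shearer's [15]. Lattice points are also used as labels in Lind's proof [10], and the iteration in Section 2 is in the spirit of the Rödl nibble.

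**Notation.** Throughout, $K\subset\mathbb R$ is a totally real number field of degree $d$. We embed it in the ring $\mathbb R^d$ by its real embeddings, $x\mapsto(x^{(1)},\dots,x^{(d)})$, with $x^{(1)}=x$. Its ring of integers $R$ is then a lattice. We write $\|x\|=\max_i|x^{(i)}|$. "Positive" refers to the first coordinate only. The real projective line is denoted by $\mathbb P$.

## 2. From density to an exact solution

Consider the rational vector space generated by symbols $[x,y]$, for $x,y\in K$, subject to $[x,y]=-[y,x]$. The *boundary* of a tuple $(x;y_1,\dots,y_k)$ is $\sum_j[x,y_j]$. In a graph with vertex labels in $K$, a vertex has *type* $(x;y_1,\dots,y_k)$ if its label is $x$ and the labels of its neighbours are $y_1,\dots,y_k$, in some order. The following gluing argument is standard.

**Lemma 1.** *Suppose that a nonempty finite collection of tuples, with positive rational weights, has total boundary zero. Then there is a labelled graph whose vertex types are exactly these tuples.*

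*Proof.* Scale the weights to even integers. For each tuple $(x;y_1,\dots,y_k)$, take as many vertices as its weight, each labelled $x$ and carrying half-edges marked $(x,y_1),\dots,(x,y_k)$. For $x\ne y$, the marks $(x,y)$ and $(y,x)$ occur equally often. Each mark $(x,x)$ occurs an even number of times. Pairing half-edges accordingly gives a multigraph with the required types.

To make it simple, orient and number its edges $e_1,\dots,e_m$. Replace each vertex $u$ by copies $(u,t)$, $t\in\mathbb Z/(2m+1)$, with the same label. If $e_k$ goes from $u$ to $v$, join $(u,t)$ to $(v,t+k)$ for all $t$. This graph is simple and has the same types. ∎

Fix $\nu\in R$ and $S\subset K$. A *star* is a tuple of one of the forms

$$(x;y_1,y_2,y_3)\ \text{ with } y_1+y_2+y_3=\nu x,\qquad (x;y_1,y_2)\ \text{ with } y_1+y_2=sx\text{ for some }s\in S.$$

A *skeleton* is a labelled graph in which every vertex type is a star.

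**Proposition 2.**

(a) *If $\nu^{(1)}\ge6$ and the closure of $S$ contains $[0,4]\times\mathbb R^{d-1}$, there is a connected skeleton with positive labels and a vertex of degree $3$.*

(b) *If $S$ is dense in $\mathbb R^d$, there is a skeleton whose labels are not all zero.*

*Proof.* We prove both parts together. In case (a) we allow only stars with positive entries. Let $\mathcal C$ be the set of nonnegative rational combinations of boundaries of stars, and write $u\to v$ if $v-u\in\mathcal C$. This relation is transitive and is preserved by nonnegative rational combinations. We use two rules.

- If $(y;x,z_1,\dots,z_k)$ is a star, then $[x,y]\to\sum_j[y,z_j]$.
- If $(y;x,x')$ is a star, then $[x,y]+[x',y]\to0$.

We will find a finite set of symbols, each of which reduces under $\to$ to a combination of symbols from the same set with total weight at most $1/2$.

**Step 1: a real model.** Let

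$$Q=\begin{pmatrix}0&2&0&0\\1&0&2&0\\0&1&0&1\\0&0&1&1\end{pmatrix}.$$

Its row sums are at most $3$, so $\det(\nu I-Q)\ne0$ in case (a).

If the determinant vanishes in case (b), take $0\ne c=(c_0,c_1,c_2,c_3)\in K^4$ with $Qc=\nu c$. The stars

$$(c_0;0,c_1,c_1),\quad(c_1;c_0,c_2,c_2),\quad(c_2;c_1,c_3,0),\quad(c_3;c_2,c_3,0),$$

with weights $1,2,4,4$, have boundary $[c_0,0]+4[c_2,0]+4[c_3,0]$. Add the same stars for $-c$, and the stars $(0;c_j,-c_j)$ for $j=0,2,3$ with weights $1,4,4$. The total boundary is zero, and Lemma 1 applies.

We may therefore assume that $\nu I-Q$ is invertible over $K$, and hence in every real embedding. Let $N$ be a large integer, and put

$$Y=\{y\in\mathbb R^d:\|y-N\|\le N/2\}.$$

For $y\in Y$, let $c_0,\dots,c_3\in\mathbb R^d$ solve $(\nu I-Q)c=(y,0,N,N)^T$, that is,

$$\nu c_0=y+2c_1,\quad \nu c_1=c_0+2c_2,\quad \nu c_2=c_1+c_3+N,\quad \nu c_3=c_2+c_3+N.\tag{1}$$

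Then $\|c_j\|\le CN$. Here $C$, and all implied constants in $O(\cdot)$ below, depend only on $K$ and $\nu$. In case (a), the series $\sum_k\nu^{-k-1}Q^k$ converges in the first coordinate and gives

$$\frac{N}{2(\nu^{(1)})^2}\le c_j^{(1)}\le\frac{3N/2}{\nu^{(1)}-3}\le\frac N2.$$

Let $X=\{x\in\mathbb R^d:\|x\|\le(C+1)N\}$, with the extra condition $0<x^{(1)}\le N$ in case (a).

Write $B(c)=\{z:\|z-c\|\le\delta N\}$. Consider points of $\mathbb R^d$ satisfying

$$z_0\in B(c_0),\quad z_1\in B\Big(\frac{\nu z_0-y}2\Big),\quad z_2\in B\Big(\frac{\nu z_1-z_0}2\Big),\quad z_3,z_4\in B(c_3),\tag{2}$$

and put

$$y_2=\nu z_2-z_1-z_3,\qquad y_3=\nu z_3-z_2-z_4.\tag{3}$$

By (1), we have $z_j=c_j+O(\delta N)$, where $c_4=c_3$, and $y_j=N+O(\delta N)$. Fix $\delta\in(0,1)$, depending only on $K$ and $\nu$, so that (2) forces all $z_j\in X$ and $y_2,y_3\in Y$.

Let $0<\varepsilon<\delta$. The quotients $(x+x')/y$, with $x,x'\in X$ and $y\in Y$, lie in a compact subset of the closure of $S$ that does not depend on $N$. Choose finitely many elements of $S$ approximating every point of this set to within $\varepsilon/2$. Let the positive integer $q$ be a common denominator for them. Then $q$ is independent of $N$, and

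$$\text{for all }x,x'\in X\text{ and }y\in Y\cap qR,\text{ some }s\in S\text{ has }sy\in R\text{ and }\|sy-x-x'\|\le\varepsilon N.\tag{4}$$

From now on, $N$ is large in terms of $\varepsilon$ and $q$. Let

$$\mathcal F=(X\cap R)\times(Y\cap qR),$$

a nonempty finite set. All stars used below have entries in $X\cup Y$, so they are allowed in case (a).

**Step 2: spreading out one symbol.** Fix $(x,y)\in\mathcal F$. By (4) with $x'=c_0$, there is $s\in S$ such that $z_0:=sy-x$ lies in $R\cap B(c_0)$. Hence $[x,y]\to[y,z_0]$.

Choose $z_1,\dots,z_4\in R$ at random, successively, in the cubes specified by (2).

- For each of $z_1$ and $z_2$, choose a uniformly random coset of $qR$ in $R$, and then a uniformly random point of that coset in the cube.
- Choose $z_3$ uniformly subject to $y_2\in qR$, and then $z_4$ uniformly subject to $y_3\in qR$.

The reflection $z\mapsto\nu z_0-y-z$ preserves the cube for $z_1$ and permutes the cosets. It therefore preserves the law of $z_1$. Averaging the stars $(z_0;y,z_1,\nu z_0-y-z_1)$ gives $[y,z_0]\to2\,\mathbb E[z_0,z_1]$. The same argument, conditionally on $z_1$, gives $\mathbb E[z_0,z_1]\to2\,\mathbb E[z_1,z_2]$. Using the stars $(z_2;z_1,z_3,y_2)$ and $(z_3;z_2,z_4,y_3)$, we obtain

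$$[y,z_0]\to4\,\mathbb E\big([z_2,y_2]+[z_3,y_3]+[z_3,z_4]\big).$$

The pair $(z_1,z_2)$ is uniform modulo $qR$. Modulo $qR$, the pair $(z_3,z_4)$ is obtained from it by applying the bijection $(u,v)\mapsto(v,\nu v-u)$ twice. So $(z_3,z_4)$ is also uniform modulo $qR$. Given their cosets, $z_3$ and $z_4$ are chosen independently and uniformly in the same cube. Their joint law is thus exactly symmetric, and $\mathbb E[z_3,z_4]=0$. Consequently

$$[x,y]\to[y,z_0]\to4\,\mathbb E[z_2,y_2]+4\,\mathbb E[z_3,y_3].\tag{5}$$

All pairs on the right belong to $\mathcal F$.

**Step 3: cancelling almost everything.** The set $\Omega$ of possible outcomes consists of all $(z_1,\dots,z_4)\in R^4$ satisfying (2) and $y_2,y_3\in qR$. Put $V=(2\delta N)^d/\operatorname{covol}(R)$. As $N\to\infty$, each cube $B(c)$ contains $(1+o(1))V/q^d$ points of each coset, uniformly in $c$. Every outcome therefore has probability $(1+o(1))q^{2d}/V^4$. For large $N$,

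$$|\Omega|\ge\tfrac12V^4q^{-2d},\qquad p|\Omega|\ge1-\varepsilon,\tag{6}$$

where $p$ is the least probability of an outcome.

By (3), an outcome is determined by $(z_2,z_3,y_2,y_3)$. Fix $j\in\{2,3\}$, and group the outcomes according to the three of these parameters other than $z_j$. The number of groups is at most

$$|X\cap R|\,|Y\cap qR|^2=O(N^{3d}q^{-2d}).$$

Within one group, use (3) to eliminate $z_1$ and $z_4$. The conditions (2) become linear inequalities, each involving at most one coordinate of $z_j$. So $z_j$ runs exactly once through $R\cap\Pi$, where $\Pi\subset X$ is a product of closed intervals.

Let $m$ be the centre of $\Pi$. By (4), choose $s\in S$ with $sy_j\in R$ and $\|sy_j-2m\|\le\varepsilon N$. The map $z\mapsto z'=sy_j-z$ is an involution of $R$. Let $Z$ be the set of $z\in R\cap\Pi$ with $z'\in\Pi$. Then

$$\sum_{z\in Z}[z,y_j]=\frac12\sum_{z\in Z}\big([z,y_j]+[z',y_j]\big)\to0.$$

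The points of $R\cap\Pi$ outside $Z$ lie within $\varepsilon N$ of the boundary of $\Pi$. They are covered by $2d$ slabs, each with one side $\varepsilon N$ and the other sides $O(N)$. So there are $O(\varepsilon N^d)$ of them.

Summing over the groups and using (6), we see that $\sum_\Omega[z_j,y_j]$ reduces to a sum of $O(\varepsilon|\Omega|)$ of its terms. Also by (6), $\mathbb E[z_j,y_j]$ equals $p\sum_\Omega[z_j,y_j]$ plus a nonnegative combination of these terms of total weight at most $\varepsilon$. Thus (5) gives, for every $e\in\mathcal F$,

$$[e]\to\sum_{e'\in\mathcal F}M_{ee'}[e'],\qquad M_{ee'}\in\mathbb Q_{\ge0},\qquad\sum_{e'}M_{ee'}=O(\varepsilon).$$

The implied constant does not depend on $q$. We can therefore choose $\varepsilon$, then $q$, then $N$, so that all row sums of $M$ are at most $1/2$.

**Step 4: removing the error.** The matrix $(I-M)^{-1}=\sum_kM^k$ is rational and nonnegative. Each $u_e=\sum_{e'}M_{ee'}[e']-[e]$ lies in $\mathcal C$, so

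$$-[e]=\sum_{e'}\big((I-M)^{-1}\big)_{ee'}\,u_{e'}\in\mathcal C.$$

That is, $[e]\to0$ for every $e\in\mathcal F$.

Take $y$ and $z_0$ as in Step 2. The second arrow of (5) now yields $[y,z_0]\to0$. This is a weighted collection of stars with boundary $[z_0,y]$, and it includes a star of degree $3$ with the nonzero entry $y$. Since $(z_0,y)\in\mathcal F$, another collection has boundary $-[z_0,y]$. Apply Lemma 1 to their union, and take a component containing a vertex of that degree-$3$ type. ∎

## 3. Dense orbits

Let $K=\mathbb Q(\kappa)$. For an integer $m$, put

$$P_m=\begin{pmatrix}0&1\\-1&\kappa-m\end{pmatrix},\qquad\text{acting by}\quad t\mapsto\frac1{\kappa-m-t}.$$

Call $W\in SL_2(K)$ *elliptic at $i$* if $|\operatorname{tr}W^{(i)}|<2$, and *hyperbolic at $i$* if $|\operatorname{tr}W^{(i)}|>2$. If $W$ is elliptic at some index, its trace is not $\pm2$, so it is elliptic or hyperbolic at every index.

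Call $W$ *mixed* if it is elliptic at one index and hyperbolic at another. At an elliptic index, a mixed element is conjugate to a rotation by an irrational multiple of $\pi$. Otherwise all conjugates of its trace would lie in $[-2,2]$.

**Lemma 3.** *Let $\Sigma\subset SL_2(K)$ be a semigroup such that the group it generates contains $P_m$ for two distinct integers $m$. Let $J\subset\{1,\dots,d\}$. Suppose that for each $i\in J$, some mixed element of $\Sigma$ is elliptic at $i$. Then the $\Sigma$-orbit of any point of $K$ is dense in $\mathbb P^J$.*

*Proof.* We first prove the following claim.

> For every nonempty $I\subset J$, some mixed element of $\Sigma$ is elliptic at exactly one index of $I$.

Choose a mixed $W\in\Sigma$ whose set $E$ of elliptic indices in $I$ is nonempty and minimal. Suppose that $E$ contains two indices $i\ne j$.

For $l\in E$, choose $g_l\in GL_2(\mathbb R)$ conjugating $W^{(l)}$ to the rotation by an angle $\phi_l$. For $A\in SL_2(K)$, direct multiplication gives

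$$\operatorname{tr}(W^nA)^{(l)}=r_l(A)\cos(n\phi_l+\psi_l),\qquad r_l(A)=\big(\|g_lA^{(l)}g_l^{-1}\|_F^2+2\big)^{1/2}\ge2.$$

Here $\|\cdot\|_F$ is the Frobenius norm, and $\psi_l$ does not depend on $n$.

Some $A\in\Sigma$ has $r_i(A)\ne r_j(A)$. Otherwise the polynomial $r_i^2-r_j^2$ vanishes on the image of $\Sigma$ in $SL_2(\mathbb R)^2$. The Zariski closure of a subsemigroup of a linear algebraic group is a group, so $r_i=r_j$ on the group generated by $\Sigma$. Since

$$(P_{m'}P_m^{-1})^kP_m=P_{m+k(m'-m)},$$

this group contains $P_m$ for arbitrarily large $m$. But $r_l(P_m^n)^{1/n}$ tends to the spectral radius of $P_m^{(l)}$. For large $m$ these radii differ for $l=i$ and $l=j$, because $\kappa^{(i)}\ne\kappa^{(j)}$. This is a contradiction.

So fix $A\in\Sigma$ with, say, $r_i(A)<r_j(A)$. By equidistribution of an irrational rotation, the set of $n$ for which $W^nA$ is elliptic at $l\in E$ has density $\frac2\pi\arcsin(2/r_l(A))$. Hence infinitely many $W^nA$ are elliptic at $i$ and hyperbolic at $j$.

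Now let $l\in I\setminus E$, and put $u_n=\operatorname{tr}(W^nA)$ and $w=\operatorname{tr}W$. Then $u_n^{(l)}=\beta\zeta^n+\gamma\zeta^{-n}$ with $\zeta$ real and $|\zeta|>1$. The element $u_1^2-wu_0u_1+u_0^2$ of $K$ is nonzero, since at the index $i$ it is the value of a positive definite form on a nonzero vector. At the index $l$ it equals $(4-(w^{(l)})^2)\beta\gamma$. So $\beta\ne0$, and $W^nA$ is hyperbolic at $l$ for all large $n$. Thus some $W^nA$ contradicts the minimality of $E$. The claim follows.

Applying the claim repeatedly, order $J$ as $i_1,\dots,i_k$ and choose mixed $W_1,\dots,W_k\in\Sigma$ such that $W_j$ is elliptic at $i_j$ and hyperbolic at $i_{j+1},\dots,i_k$. Let $Z\subset\mathbb P^k$ be the closure of the orbit, so that $\Sigma Z\subset Z$. Let $p_0$ be a point of the orbit. For $j\ge1$, let $p_j\in\mathbb P^{k-j}$ consist of the attracting fixed points of $W_j$ at $i_{j+1},\dots,i_k$.

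No entry of $p_{j-1}$ is fixed by $W_j$. Indeed, the fixed points of $W_j$ are the roots of a binary quadratic form over $K$ with discriminant $(\operatorname{tr}W_j)^2-4$. This is negative at $i_j$, so the form is irreducible over $K$. That settles the case $j=1$. For $j>1$, a common fixed point would make the forms of $W_{j-1}$ and $W_j$ proportional over $K$. This is impossible, as their discriminants have opposite signs at $i_j$.

We now show by induction that $Z\supset\mathbb P^j\times\{p_j\}$. The map $W_j^n$ sends $\mathbb P^{j-1}\times\{p_{j-1}\}$ onto $\mathbb P^{j-1}\times\{W_j^np_{j-1}\}$. The coordinate $i_j$ of $W_j^np_{j-1}$ follows an irrational rotation, and the later coordinates converge to $p_j$. This proves the induction step. The case $j=k$ is the lemma. ∎

## 4. Proof of Theorem B

Let $\alpha$ be an algebraic integer with all conjugates in $[-D,D]$. The numbers $\pm D$ are eigenvalues of $K_{D,D}$, so assume that all conjugates lie in $(-D,D)$. Take $\kappa=\alpha$, $K=\mathbb Q(\alpha)$ and

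$$\mathcal M=\{-(D-2),-(D-4),\dots,D-2\}.$$

The elements of $\mathcal M$ are the sums of $D-2$ signs $\pm1$. They are also the eigenvalues of the $(D-2)$-dimensional cube.

Suppose first that some $P_m$ with $m\in\mathcal M$ is elliptic at every index. By Kronecker's theorem, $\alpha-m$ is an eigenvalue of a cycle. Then $\alpha$ is an eigenvalue of the Cartesian product of this cycle and the cube, which is $D$-regular.

Otherwise, let $\Sigma$ be the semigroup generated by the $P_m$, $m\in\mathcal M$. The intervals $(m-2,m+2)$ cover $(-D,D)$, so at each index some generator is elliptic, and that generator is mixed. By Lemma 3, the set $T=(\Sigma\cdot1)\setminus\{\infty\}$ is dense in $\mathbb R^d$. Apply Proposition 2(b) with

$$\nu=\alpha-(D-3),\qquad S=\nu-T.$$

Let $v$ be a vertex of degree $2$ in the resulting skeleton, with $s=\nu-t$ and $t=P_{m_1}\cdots P_{m_k}\cdot1$. Define

$$x_{k+1}=x_k=1,\qquad x_{j-1}=(\alpha-m_j)x_j-x_{j+1}\quad(1\le j\le k).$$

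The projective ratio $x_1/x_0$ equals $t\ne\infty$, so $x_0\ne0$. Multiply the sequence by a scalar so that $x_0$ becomes the label of $v$. Attach to $v$ a pendant path with labels $x_1,\dots,x_k$.

After doing this at every vertex of degree $2$, each vertex $v$ satisfies

$$\alpha x_v=\sum_{u\sim v}x_u+n_vx_v,$$

where $n_v$ is a sum of $D-\deg v$ signs. Explicitly, $n_v=D-3$ on the skeleton, $n_v=m_j$ at the $j$th vertex of a path for $j<k$, and $n_v=m_k+1$ at its end.

Extend the type of each $v$ by the corresponding $D-\deg v$ entries $\pm x_v$. This gives tuples $(x;y_1,\dots,y_D)$ with $\sum y_j=\alpha x$. These tuples, together with their entrywise negatives, have total boundary zero: the edges of the graph cancel, $[x,x]=0$, and $[x,-x]+[-x,x]=0$. Lemma 1 gives a $D$-regular graph with a nonzero eigenvector for $\alpha$. ∎

## 5. Caterpillars

For Theorem A, the pendant trees must carry positive labels. For a real parameter $z>0$ and an integer $m\ge0$, put

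$$f_m(\tau)=\frac{z}{z-m-\tau}.$$

For a nonempty word $w=m_1\cdots m_k$, put $f_w=f_{m_1}\circ\dots\circ f_{m_k}$. Call $w$ *admissible at* $\tau\ge0$ if all $k$ denominators met in evaluating $f_w(\tau)$ are positive. Induction on $k$ gives the following fact.

**Monotonicity.** If $w$ is admissible at $\tau$, it stays admissible when $z$ is increased or $\tau\ge0$ is decreased, and the value $f_w(\tau)$ does not increase.

For $z>4$, the map $f_0$ has an attracting fixed point $a$ and a repelling fixed point $b$, with

$$1<a<2<b,\qquad a+b=ab=z.$$

The number $b$ is strictly increasing in $z$. If $a\le c<b$, then $f_0$ is admissible on $[0,c]$ and maps this interval into itself, and $f_0^n\to a$ uniformly on it.

The next lemma is a form of Shearer's construction.

**Lemma 4.** *Let $z>2+\sqrt5$. The values $f_w(a)$, over words $w$ admissible at $a$, are dense in $[a,\infty)$.*

*Proof.* Since $z=a^2/(a-1)$, the hypothesis is equivalent to $a^2<a+1$. This gives

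$$a+1<b,\qquad(z-1)(a+1)<2z.\tag{7}$$

Fix $\tau_0\ge a$. For $n\ge1$, choose the integer $m_n$ so that

$$\tau_n:=z-m_n-z/\tau_{n-1}\in[a,a+1).$$

Then $m_n\ge0$, because $z-z/a=a$. Also $\tau_{n-1}=f_{m_n}(\tau_n)$, and the word $m_1\cdots m_n$ is admissible at $\tau_n$. Hence it is admissible at $a$.

Put $\ell=\sqrt z$, $x_0=1$ and $x_{n+1}=\tau_nx_n/\ell$. Then

$$x_{n+1}+x_{n-1}=(\ell-m_n/\ell)x_n\qquad(n\ge1).\tag{8}$$

We show that $(x_n)$ is bounded. Let

$$E_n=\ell x_nx_{n+1}-x_n^2-x_{n+1}^2=x_n^2(\tau_n-a)(b-\tau_n)/z.$$

By (8), $E_n-E_{n-1}=(x_{n+1}-x_{n-1})m_nx_n/\ell$. If $n\ge2$ and $m_n\ge1$, then (7) gives

$$\frac{x_{n+1}}{x_{n-1}}=\frac{(z-m_n)\tau_{n-1}}z-1<1.$$

So $E_n\le E_1$ for all $n\ge1$. If $x_{n+1}\ge x_n$ with $n\ge1$, then $\ell\le\tau_n<a+1$, and therefore

$$x_n^2\le\frac{zE_1}{(\ell-a)(b-a-1)},\qquad x_{n+1}\le(a+1)x_n/\ell.$$

Thus the sequence can increase only while it is below a fixed bound. So $x_n\le C$ for some $C$ and all $n$.

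Fix $n$, and put $\tau'_n=a$ and $\tau'_{k-1}=f_{m_k}(\tau'_k)$ for $k\le n$. Define $x'_0=1$ and $x'_{k+1}=\tau'_kx'_k/\ell$. These positive numbers also satisfy (8) at the indices $1,\dots,n$. Hence $x_{k+1}x'_k-x_kx'_{k+1}$ has the constant value $\Delta=(\tau_0-\tau_0')/\ell\ge0$ for $0\le k\le n$. It follows that

$$\frac{n\Delta}{C^2}\le\sum_{k=0}^n\frac{\Delta}{x_kx_{k+1}}=\frac{x'_0}{x_0}-\frac{x'_{n+1}}{x_{n+1}}<1.$$

So $f_{m_1\cdots m_n}(a)=\tau'_0$ tends to $\tau_0$. ∎

Now let $\lambda>3/\sqrt2$ satisfy (P). Put $\mu=\lambda^2$ and $K=\mathbb Q(\mu)$. Order the embeddings so that the conjugates of $\mu$ are

$$\mu=\mu_1>\mu_2>\dots>\mu_d>0.$$

When $\mu_i>4$, write $a_i,b_i$ for the fixed points at $z=\mu_i$.

With $z=\mu$, each $f_w$ is an invertible Möbius map over $K$. Put $\tau_w=f_w(0)\in K\cup\{\infty\}$. Its $i$th coordinate is $f_w(0)$ computed with $z=\mu_i$. Let $\mathcal W_i$ be the set of words admissible at $0$ for $z=\mu_i$. For $w\in\mathcal W_1$ we have $\tau_w\in K$.

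**Proposition 5.** *The closure of $\{\tau_w:w\in\mathcal W_1\}$ contains $[a_1,\infty)\times\mathbb R^{d-1}$.*

*Proof.* Let $z_*=3+\sqrt2$, so that $2+\sqrt5<z_*<9/2<\mu$. Let $h$ be the largest index with $\mu_h\ge z_*$. For $1\le i\le h$, consider two statements.

- $(H_i)$: for some $c<b_i$, the words $w\in\mathcal W_i$ with $\tau_w^{(i)}\le c$ give a dense set of points $(\tau_w^{(i+1)},\dots,\tau_w^{(d)})$ in $\mathbb P^{d-i}$.
- $(H_i')$: the closure of $\{(\tau_w^{(i)},\dots,\tau_w^{(d)}):w\in\mathcal W_i\}$ contains $[a_i,\infty)\times\mathbb P^{d-i}$.

The proposition is $(H_1')$.

*Proof of $(H_h)$.* Use the coordinate $t=\tau-1$, and put $\kappa=z-2$. Then $f_0\circ f_m$ is the map $P_m$, and the word $0m$ is admissible at $\tau$ if $\kappa-m-t>0$. Let $\Sigma$ be the semigroup generated by $P_0$ and $P_0P_1P_0$, which correspond to the words $00$ and $000100$. At $z=z_*$, the maps $P_0,P_1,P_0$ act successively on $t=1$ by

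$$1\mapsto1/\sqrt2\mapsto\sqrt2\mapsto1.$$

By monotonicity, for every $z\ge z_*$ both words are admissible for $\tau\in[0,2]$ and map this interval into itself. Hence every concatenation $w$ of them lies in $\mathcal W_h$ and has $\tau_w^{(h)}\le2<b_h$.

The two generators have traces $\kappa$ and $\kappa^3-\kappa^2-3\kappa+1$. The second expression is increasing for $\kappa\ge2$. It equals $-1$ at $\kappa=2$ and $2$ at $\kappa=1+\sqrt2$.

Now take $\kappa=\mu-2\in K$. Both generators are hyperbolic at the index $1$. For $i>h$ we have $-2<\kappa^{(i)}<1+\sqrt2$, so one of them is elliptic at $i$. The group they generate contains $P_0$ and $P_1$. Lemma 3, with $J=\{h+1,\dots,d\}$ and the starting point $t=-1$, gives $(H_h)$.

*$(H_i)$ implies $(H_i')$.* Let $U$ be an open interval meeting $[a_i,\infty)$, and take $z=\mu_i$. By Lemma 4 and continuity, some word $v$ is admissible on a neighbourhood of $a_i$ and maps it into $U$. For large $n$, the word $v0^n$ is admissible on $[0,c]$ and maps it into $U$. Prefix this fixed word to all the words given by $(H_i)$. It acts on the later coordinates by a homeomorphism of $\mathbb P^{d-i}$, so those coordinates remain dense.

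*$(H_i')$ implies $(H_{i-1})$ for $i\ge2$.* Choose $c\in(b_i,b_{i-1})$. Consider the words $0^nw$, where $n\ge0$, $w\in\mathcal W_i$ and $\tau_w^{(i)}\in(a_i,c)$. By monotonicity, $w\in\mathcal W_{i-1}$ and $\tau_w^{(i-1)}\le c$. The same holds for $0^nw$, since $f_0$ preserves $[0,c]$ when $z=\mu_{i-1}$.

When $z=\mu_i$, the interval $(a_i,c)$ contains the repelling fixed point $b_i$. Its images under the maps $f_0^n$ therefore cover $\mathbb P\setminus\{a_i\}$. By $(H_i')$, the coordinates $i,\dots,d$ of the values of our words are dense in $\mathbb P^{d-i+1}$. ∎

## 6. Proof of Theorem A

Keep the notation of Proposition 5. Write $\lambda=\theta+1/\theta$ with $\theta>1$. The hypothesis $\lambda>3/\sqrt2$ says that $\theta>\sqrt2$. We also have $a_1=\lambda/\theta$. Put

$$u_k=\frac{\theta^k-\theta^{-k}}{\theta-\theta^{-1}},\qquad\text{so that}\qquad u_0=0,\quad u_1=1,\quad u_{k+1}=\lambda u_k-u_{k-1}.$$

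Let $L\ge4$ be even. Then $u_{L-1}$ and $u_L/\lambda$ are positive elements of $\mathbb Z[\mu]$, and $u_{L-1}=u_L/\theta-\theta^{-L}$. Define

$$\nu=\lambda u_L-3u_{L-1}\in R,\qquad s_w=\lambda u_L-2u_{L-1}-\frac{u_L}\lambda\,\tau_w\in K,\qquad S=\{s_w:w\in\mathcal W_1\}.$$

We have $\nu^{(1)}=(\theta-2/\theta)u_L+3\theta^{-L}$. Since $\theta>\sqrt2$, we can choose $L$ with $\nu^{(1)}\ge6$.

The affine map $\tau_w\mapsto s_w$ is invertible in every coordinate. In the first coordinate it is decreasing and sends $a_1$ to $\nu^{(1)}-\theta^{-L}>4$. By Proposition 5, the closure of $S$ contains $[0,4]\times\mathbb R^{d-1}$. Proposition 2(a) gives a connected skeleton $H$ with positive labels $X_v$ and a vertex of degree $3$. We turn it into a graph $G$ in two steps.

**Subdivide the edges.** Replace each edge $vv'$ by a path $v=p_0,p_1,\dots,p_L=v'$, and label $p_k$ by

$$u_{L-k}X_v+u_kX_{v'}.$$

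Thus $v$ gets the label $u_LX_v$. The eigenvalue equation for $\lambda$ holds at all interior vertices of these paths. If $v$ has degree $3$, the labels of its neighbours sum to $3u_{L-1}X_v+\nu X_v=\lambda u_LX_v$, so the equation holds at $v$ too.

**Attach caterpillars.** Let $v$ have degree $2$ in $H$, with star parameter $s_w$, where $w=m_1\cdots m_k\in\mathcal W_1$. Attach a pendant path $v_1,\dots,v_k$ to $v$, and attach $m_j$ leaves to $v_j$. Put

$$\tau_{k+1}=0,\qquad\tau_j=f_{m_j}(\tau_{j+1}),\qquad x_0=u_LX_v,\qquad x_j=\tau_jx_{j-1}/\lambda.$$

Label $v_j$ by $x_j$ and its leaves by $x_j/\lambda$. These labels are positive because $w$ is admissible. The equation clearly holds at the added leaves. At $v_j$, with $x_{k+1}=0$, the labels of the neighbours sum to

$$x_{j-1}+x_{j+1}+\frac{m_jx_j}\lambda=\frac{x_j}{\lambda}\Big(\frac\mu{\tau_j}+\tau_{j+1}+m_j\Big)=\lambda x_j.$$

At $v$, they sum to $(2u_{L-1}+s_w+u_L\tau_w/\lambda)X_v=\lambda u_LX_v$.

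The connected graph $G$ thus has a positive eigenvector with eigenvalue $\lambda$. By the Perron–Frobenius theorem, its spectral radius is $\lambda$. It is bipartite because $L$ is even. Finally, $H$ has more edges than vertices, and neither step changes the difference. ∎

## 7. Consequences

**An optimal form of Estes's theorem.** Let $\alpha$ be a totally real algebraic integer, and let $\lambda$ be the largest absolute value of a conjugate of $\alpha$. Then $\lambda$ satisfies (P). The spectrum of a bipartite graph is closed under conjugation and negation. So if $\lambda>3/\sqrt2$, then $\alpha$ is an eigenvalue of a graph with spectral radius exactly $\lambda$, the least value possible.

**Hypergraphs.** Add $r-2$ new vertices to each edge of $G$. By [11, Corollary 1], and in the normalization used there, we obtain a connected $r$-uniform hypergraph with spectral radius $(r-1)!\,\lambda^{2/r}$. This holds for every $r\ge3$ and every $\lambda>3/\sqrt2$ satisfying (P).

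**Equiangular lines.** Let $N_\gamma(n)$ be the maximum number of lines in $\mathbb R^n$ with common angle $\arccos\gamma$, and put $\lambda=(1-\gamma)/(2\gamma)$. The *spectral radius order* $k(\lambda)$ is the least order of a graph with spectral radius $\lambda$, or $\infty$ if there is none [7]. Jiang, Tidor, Yao, Zhang and Zhao [8] proved that $N_\gamma(n)/n$ tends to $k(\lambda)/(k(\lambda)-1)$ if $k(\lambda)<\infty$, and to $1$ otherwise. Theorem A makes this dichotomy explicit.

**Corollary D.** *For $0<\gamma<1/(1+3\sqrt2)$, we have $\lim_n N_\gamma(n)/n>1$ if and only if $(1-\gamma)/(2\gamma)$ satisfies* (P).

For algebraic $\lambda>3/\sqrt2$, the number $k(\lambda)$ is therefore computable: test (P), and if it holds, enumerate graphs.

**Stretch factors.** Pankau [12] proved that every Salem number has a power that is a pseudo-Anosov stretch factor. Liechti and Pankau [9] extended this to bi-Perron units whose conjugates are real or of modulus one. In the following range no power is needed.

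**Corollary E.** *Let $\xi>2$ be an algebraic unit, each of whose conjugates lies on the unit circle or in $[1/\xi,\xi]$. Then $\xi$ is the stretch factor of a pseudo-Anosov map of a closed orientable surface. In particular, this holds for every Salem number greater than $2$.*

*Proof.* The algebraic integer $\mu=\xi+\xi^{-1}+2$ exceeds $9/2$ and has all conjugates in $[0,\mu]$. So $\lambda=\sqrt\mu$ satisfies (P). Let $G$ be the bipartite graph of Section 6, with positive eigenvector $x$.

We apply Thurston's construction [17]. For each edge $uv$, with $u$ in the first colour class, take a rectangle of height $x_u$ and width $x_v$. Glue the rectangles belonging to each $u$ cyclically into a horizontal cylinder, and those belonging to each $v$ into a vertical cylinder. This gives a closed connected translation surface. It is not a torus: on a torus, parallel cylinders would contain equally many rectangles, whereas one colour class of $G$ has vertices of degrees $2$ and $3$.

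In each cylinder, the ratio of circumference to width is $\lambda$. The horizontal and vertical multitwists are therefore affine, with derivatives

$$\begin{pmatrix}1&\lambda\\0&1\end{pmatrix},\qquad\begin{pmatrix}1&0\\-\lambda&1\end{pmatrix}.$$

The product of these matrices has trace $2-\lambda^2=-(\xi+\xi^{-1})$. So the product of the multitwists is pseudo-Anosov with stretch factor $\xi$. ∎
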